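\documentclass[leqno,a4paper,11pt]{amsart}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\Quot}{\mathrm{Quot}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\wtN}{\widetilde{\mathcal{N}}}
\newcommand{\dd}{\mathrm{d}}

\title{Rational and non-rational singularities of two-step nested Hilbert schemes}
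\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a smooth surface in characteristic $0$, and let $\Hilb^{(m,n)}(S)$ be the scheme of nested pairs $Z_1\supseteq Z_2$ of finite subschemes of lengths $m>n$. It has rational singularities for $n=1$ by Song, and for $n=2$ by Ramkumar and Sammartano. We prove that it has rational singularities whenever $\min(n,m-n)\le 10$, and that it does not when $\min(n,m-n)\ge21$ and $m\ge57$. For all $m>n$ it is normal and Cohen--Macaulay: we show that its frame bundle is smooth over the scheme of pairs of commuting matrices, to which a recent theorem of Sempliner and Yang applies. Rationality is governed by the convergence of an explicit integral, symmetric in $n$ and $m-n$. As further consequences, the variety of pairs of commuting $d\times d$ matrices has rational singularities for $d\le10$ but not for $d\ge21$, and a conjecture of Stark on Quot schemes of surfaces is false.
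\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

By a theorem of Fogarty \cite{Fog68}, the Hilbert scheme $\Hilb^n(S)$ of points on a smooth surface is smooth. The situation changes for the \emph{nested Hilbert scheme} $\Hilb^{(m,n)}(S)$, whose points are the pairs $Z_1\supseteq Z_2$ of finite subschemes of lengths $m>n\ge1$. It is smooth only if $m-n=1$ \cite{Che}. For $n=1$ it is normal and Cohen--Macaulay \cite{Fog73}, and in fact it has rational singularities \cite{Song}. Ramkumar and Sammartano \cite[Theorem 1.1]{RS} proved that $\Hilb^{(m,2)}(S)$ is irreducible, nonsingular in codimension $3$, and has rational singularities. They asked whether $\Hilb^{(m,n)}(S)$ is always irreducible, and whether it is reduced, normal, Cohen--Macaulay, or has rational singularities \cite[Section 9.2]{RS}. Irreducibility was then proved by Gangopadhyay, Rasul and Sebastian \cite{GRS}, and certain longer chains are treated in \cite{RT}. We know of no earlier result on the singularities for a fixed $n\ge3$ and arbitrary $m$.

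In this paper we answer the remaining questions. The first three have a positive answer, while the last one depends on $m$ and $n$.

\begin{thm}\label{Main}
Let $S$ be a smooth connected quasi-projective surface over an algebraically closed field of characteristic $0$, and let $m>n\ge1$.
\begin{enumerate}
\item $\Hilb^{(m,n)}(S)$ is a normal Cohen--Macaulay variety of dimension $2m$, nonsingular in codimension $3$.
\item If $\min(n,m-n)\le10$, then $\Hilb^{(m,n)}(S)$ has rational singularities.
\item If $\min(n,m-n)\ge21$ and $m\ge57$, then $\Hilb^{(m,n)}(S)$ does not have rational singularities.
\end{enumerate}
\end{thm}

The smallest non-rational example that we find is $\Hilb^{(51,23)}(S)$. We do not determine the exact boundary between (2) and (3); see Section \ref{SecConclusions}.

The proof begins with the module $I_{Z_2}/I_{Z_1}$, which has length $d=m-n$. We show that every deformation of this module is induced by a deformation of the pair. Hence the singularities of the nested Hilbert scheme are singularities of the \emph{commuting scheme}
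\[
\cC_d=\{(X,Y)\in\mathfrak{gl}_d\times\mathfrak{gl}_d : XY=YX\}.
\]
Sempliner and Yang \cite{SY} have recently proved that $\cC_d$ is normal and Cohen--Macaulay, as conjectured by Artin and Hochster, and this leads to (1).

To study rationality, we describe the canonical sheaf by determinants. Let $\cM_k$ be the finite set of $k$-tuples $f=(f_1,\dots,f_k)$ of distinct monomials in $x,y$ of degree less than $k$. For $p=(p_1,\dots,p_k)\in(\C^2)^k$, put
\[
\Delta_f(p)=\det\big(f_i(p_j)\big),\qquad \Phi_k(p)=\max_{f\in\cM_k}|\Delta_f(p)|.
\]

\begin{thm}\label{Criterion}
Let $n,d\ge1$ and $m=n+d$. The scheme $\Hilb^{(m,n)}(\Af^2_\C)$ has rational singularities if and only if the function
\[
\Psi(p)=\frac{\Phi_n(p_1,\dots,p_n)\,\Phi_d(p_{n+1},\dots,p_m)}{\Phi_m(p_1,\dots,p_m)}
\]
is locally square integrable on $(\C^2)^m$. In particular, $\Hilb^{(m,n)}(\Af^2_\C)$ has rational singularities if and only if $\Hilb^{(m,m-n)}(\Af^2_\C)$ does.
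\end{thm}

Letting all the points collide at the same speed gives Theorem \ref{Main} (3). The symmetry in Theorem \ref{Criterion} reduces Theorem \ref{Main} (2) to the single variety $\cC_{10}$, which we treat by estimating volumes of conjugacy classes. For instance, the rationality of $\Hilb^{(m,2)}$ is in this way equivalent to that of the determinantal variety $\cC_2$. We also obtain the following.

\begin{cor}\label{CorIntro}
We work over $\C$.
\begin{enumerate}
\item The variety $\cC_d$ has rational singularities if $d\le10$, and does not if $d\ge21$.
\item Let $\cE$ be a vector bundle of rank $r$ on a smooth projective surface. The scheme $\Quot^d(\cE)$ of length $d$ quotients has rational singularities if $d\le10$. It does not if $r\ge7$ and $d\ge36$, or if $r\ge9$ and $d\ge21$.
\end{enumerate}
\end{cor}

Stark conjectured that $\Quot^d(\cE)$ always has rational singularities, and proved this for $d=2$ \cite{Sta}. The preprint \cite{CZ} asserts that commuting varieties are Gorenstein with rational singularities. This is incompatible with (1); the Gorenstein assertion already fails for $\cC_2$.

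Several of our tools come from earlier work. Deforming Hilbert--Burch matrices goes back to Schaps \cite{Sch} and is also the starting point of the local analysis in \cite{RS}. Bulois and Evain \cite{BE} relate nested Hilbert schemes to commuting matrices in a different way, using $m\times m$ matrices in a parabolic subalgebra. The determinants $\Delta_f$ are central to Haiman's work \cite{Hai}, and Ginzburg \cite{Gin} described the canonical sheaf of the normalization of $\cC_d$ by alternating functions. Scala \cite{Sca} used the order of vanishing of the $\Delta_f$ to show that isospectral Hilbert schemes are eventually not log canonical; our obstruction to rationality is of the same kind. The change of variables in Section \ref{SecVolume} is the classical one from Harish-Chandra's descent of orbital integrals.

\subsection{Organization}
Section \ref{SecPrelim} collects the results that we quote, together with a test for rational singularities. In Section \ref{SecSmooth} we pass from nested pairs to commuting matrices. Section \ref{SecCriterion} proves Theorem \ref{Criterion}, and Section \ref{SecNonRational} derives the non-rational examples from it. Sections \ref{SecForms} and \ref{SecVolume} show that $\cC_{10}$ has rational singularities. The pieces are assembled in Section \ref{SecProof}, and Section \ref{SecConclusions} discusses what remains open.

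\subsection{Notation}
We work over $\C$; this is no restriction, by Remark \ref{RemPlane}. Let $R=\C[x,y]$ and $\mm=(x,y)$. We always have $m=n+d$ with $n,d\geq 1$, and we abbreviate
\[
\cN=\cN_{n,d}=\Hilb^{(m,n)}(\Af^2),\qquad \Hilb^k=\Hilb^k(\Af^2).
\]
A point of $\cN$ is a {\bf pair} $(I,J)$ of ideals $I\subseteq J\subseteq R$ of colengths $m$ and $n$. For $p_i=(x_i,y_i)\in\C^2$, we write $\dd p=\bigwedge_i(\dd x_i\wedge \dd y_i)$. The letter $C$ denotes positive constants, which may change from line to line.

We let $\delta(k)$ be the least possible sum of the degrees of $k$ distinct monomials in $x,y$. Explicitly,
\begin{equation}\label{EqDelta}
\delta(k)=\frac{a^3-a}{3}+ab\qquad\text{if }\ k=\binom{a+1}{2}+b,\quad 0\le b\le a.
\end{equation}
Each $\Delta_f$ with $f\in\cM_k$ is homogeneous of degree at least $\delta(k)$.

\section{Preliminaries}\label{SecPrelim}

Normality, the Cohen--Macaulay property, rationality of singularities and nonsingularity in a given codimension can be checked on complete local rings. They ascend along smooth morphisms and descend along smooth surjective ones. We use these facts freely.

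\begin{remark}\label{RemPlane}
The complete local ring of a nested Hilbert scheme at a pair depends only on the completions of the two ideals at the points of the support. It is the completed tensor product of the contributions of these points; see \cite[Lemmas 2.6 and 4.4]{RS}. So $\Hilb^{(m,n)}(S)$ and $\Hilb^{(m,n)}(\Af^2)$ have the same complete local rings at closed points. The latter scheme is defined over $\mathbb Q$, and the four properties above are insensitive to field extensions in characteristic $0$. It therefore suffices to study them for $S=\Af^2_\C$.

Adding a reduced point away from the support, to $Z_1$ alone or to both $Z_1$ and $Z_2$, multiplies the germ by a smooth factor. Consequently,
\begin{equation}\label{EqMonotone}
\text{if $\cN_{n,d}$ has rational singularities, then so does $\cN_{n',d'}$ for all $n'\le n$, $d'\le d$.}
\end{equation}
\end{remark}

\begin{thm}\label{Quoted}
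The following statements hold.
\begin{enumerate}
\item \cite{GRS} For a smooth connected surface $S$, the scheme $\Hilb^{(m,n)}(S)$ is irreducible. Thus the pairs of reduced subschemes are dense, and its dimension is $2m$.
\item \cite{SY} The scheme $\cC_d$, defined by the entries of $XY-YX$, is normal and Cohen--Macaulay.
\item \cite{MT,Pop} The scheme $\cC_d$ is irreducible, and its singular locus has codimension at least $4$.
\item \cite{Bri} The locus of $\mm$-primary ideals in $\Hilb^k$ is irreducible of dimension $k-1$.
\end{enumerate}
\end{thm}

Let $X$ be a normal variety. A section $\eta$ of $\omega_X$ is a regular top form on the smooth locus, and it defines a measure $|\eta|^2$ there. We call $\eta$ {\bf locally square integrable} if every point of $X$, singular or not, has a Euclidean neighborhood of finite measure. A meromorphic top form on a manifold is locally square integrable exactly when it has no poles. Hence $\eta$ is locally square integrable if and only if it is regular on a resolution of $X$. Kempf's criterion \cite[Lemma 5.12]{KM} therefore reads as follows: \emph{a normal variety $X$ has rational singularities if and only if it is Cohen--Macaulay and all local sections of $\omega_X$ are locally square integrable.}

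The next lemma lets us test only a few sections, without knowing that they generate $\omega_X$.

\begin{lemma}\label{LemTest}
Let $X$ be a normal Cohen--Macaulay variety, and $\theta_1,\dots,\theta_r\in H^0(X,\omega_X)$. Let $\pi:\Gamma\to X$ be a proper birational morphism of varieties, and $X^\circ\subseteq X$ a smooth open subset. Assume that
\begin{enumerate}
\item[(a)] $\pi$ is an isomorphism over $X^\circ$, and $\Gamma\setminus\pi^{-1}(X^\circ)$ has codimension at least $2$ in $\Gamma$;
\item[(b)] $\Gamma$ is covered by open sets $\Gamma_1,\dots,\Gamma_r$ such that $\theta_i$ has no zero on $\Gamma_i\cap\pi^{-1}(X^\circ)$.
\end{enumerate}
Then $X$ has rational singularities if and only if every $\theta_i$ is locally square integrable.
\end{lemma}

\begin{proof}
Necessity is part of Kempf's criterion. For the converse we may assume that $\Gamma$ is normal, since normalization preserves (a) and (b). Let $\eta$ be a section of $\omega_X$ on an open set $U$. The function $\eta/\theta_i$ is regular on $\Gamma_i\cap\pi^{-1}(U\cap X^\circ)$ by (b), hence on $\Gamma_i\cap\pi^{-1}(U)$ by (a). If $K\subseteq U$ is compact, then $\pi^{-1}(K)$ is a finite union of compact sets, each contained in some $\Gamma_i$. Thus $|\eta|^2\le C\sum_i|\theta_i|^2$ on $K\cap X^\circ$, and $\eta$ is locally square integrable.
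\end{proof}

\section{Reduction to commuting matrices}\label{SecSmooth}

The quotients $J/I$ form a vector bundle of rank $d$ on $\cN$. Let $\wtN\to\cN$ be its frame bundle, a principal $\GL_d$-bundle parametrizing pairs together with a basis of $J/I$. The matrices of multiplication by $x$ and $y$ define a morphism $\varphi:\wtN\to\cC_d$. This section is devoted to the following result.

\begin{thm}\label{ThmSmooth}
The morphism $\varphi:\wtN\to\cC_d$ is smooth. It is surjective if $n\ge\binom d2$.
\end{thm}

We need the Hilbert--Burch theorem in families \cite{Sch}, \cite[Theorem 8.3]{Har}. Let $A'\to A$ be a surjection of local Artinian $\C$-algebras, and put $\Lambda=A[[x,y]]$, $\Lambda'=A'[[x,y]]$. If $\Lambda/J$ is finite and flat over $A$, there is an exact sequence
\begin{equation}\label{EqHB}
0\longrightarrow\Lambda^s\xrightarrow{\ B\ }\Lambda^{s+1}\longrightarrow J\longrightarrow0
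\end{equation}
whose second map is given by the signed maximal minors of $B$. (The unit ideal corresponds to $s=0$.) Moreover, for \emph{any} lift $B'$ of $B$ to $\Lambda'$, the ideal $J'$ of maximal minors of $B'$ has the analogous resolution, and $\Lambda'/J'$ is flat over $A'$.

\begin{proof}[Proof of Theorem \ref{ThmSmooth}]
We check the infinitesimal lifting criterion. We are given a pair $(I,J)$ over $A$ with a basis of $Q=J/I$, and an $A'[x,y]$-module $Q'$, free over $A'$ with a given basis, which lifts $Q$. It suffices to lift $J$ to a flat family $J'$, and the surjection $J\to Q$ to a surjection $J'\to Q'$. Indeed, let $I'$ be its kernel. Then $A'[x,y]/I'$ is an extension of two flat $A'$-modules, and $I'$ reduces to $I$ because $Q'$ is flat.

This problem splits over the points of the support, so we may work in $\Lambda$ and $\Lambda'$. Choose a resolution \eqref{EqHB}, and let $\psi:\Lambda^{s+1}\to J\to Q$ be the composition. Lift it to $\psi':\Lambda'^{\,s+1}\to Q'$, which is surjective by Nakayama's lemma. As $Q'$ is flat over $A'$, the map $\ker\psi'\to\ker\psi$ is surjective. The columns of $B$ lie in $\ker\psi$, so they can be lifted to $\ker\psi'$. We obtain a lift $B'$ of $B$ with $\psi'B'=0$. Its ideal of maximal minors $J'\cong\operatorname{coker}B'$ is a flat lift of $J$, and $\psi'$ induces the required surjection $J'\to Q'$.

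The image of $\varphi$ is thus open, and it is stable under the scaling $(X,Y)\mapsto(tX,tY)$. Suppose $n\ge\binom d2$, and let $L$ be the ideal of $n-\binom d2$ distinct points other than the origin. The pair $(\mm^d\cap L,\ \mm^{d-1}\cap L)$ has quotient $\mm^{d-1}/\mm^d$, so the image contains $(0,0)$. It is therefore all of $\cC_d$.
\end{proof}

\begin{cor}\label{CorCM}
The scheme $\cN_{n,d}$ is normal, Cohen--Macaulay, and nonsingular in codimension $3$. It has rational singularities if $\cC_d$ does, and the converse holds for $n\ge\binom d2$.
\end{cor}

\begin{proof}
Apply Theorem \ref{Quoted} (2), (3) to the smooth morphisms $\cN\leftarrow\wtN\to\cC_d$.
\end{proof}

\section{An integrability criterion}\label{SecCriterion}

Here we prove Theorem \ref{Criterion} by applying Lemma \ref{LemTest} to $\cN$. The first task is to construct the modification $\Gamma$.

Let $\Gamma\subseteq\Hilb^m\times\Hilb^n\times\Hilb^d$ be the closure of the set of triples $(J\cap K,J,K)$, where $J$ and $K$ define disjoint reduced subschemes. Every $(I,J,K)\in\Gamma$ satisfies $I\subseteq J\cap K$, and the zero-cycle of $I$ is the sum of those of $J$ and $K$. Since the Hilbert--Chow morphism is proper, the projection $\pi:\Gamma\to\cN$ is proper.

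Let $\cN^\circ\subseteq\cN$ be the open set where $R/I$ is supported at $m-1$ or more points. On $\cN^\circ$ the module $J/I$ is cyclic, so $(I,J)\mapsto I:J$ is a morphism to $\Hilb^d$. Its graph is $\pi^{-1}(\cN^\circ)$, and thus $\pi$ is an isomorphism over $\cN^\circ$.

\begin{lemma}\label{LemSmall}
The set $\Gamma\setminus\pi^{-1}(\cN^\circ)$ has codimension at least $2$ in $\Gamma$.
\end{lemma}

\begin{proof}
Stratify $\Gamma$ by the colengths $m_i=n_i+d_i$ of $I,J,K$ at the points of the support. Let $t_i$ be the dimension of the set of triples of ideals with these colengths, supported at the origin, such that $I\subseteq J\cap K$. The stratum has dimension at most $\sum_i(2+t_i)$, so its codimension is at least $\sum_i c_i$, where $c_i=2m_i-2-t_i$.

If $m_i\le2$ or $n_id_i=0$, then $I$ determines $J$ and $K$. Thus $t_i=m_i-1$ by Theorem \ref{Quoted} (4), and $c_i=m_i-1$. In the remaining case we may assume by symmetry that $n_i\ge2$ and $d_i\ge1$. The product of the three punctual Hilbert schemes is irreducible of dimension $2m_i-3$. The condition $I\subseteq J$ defines a proper closed subset of it, because $(y,x^{m_i})\not\subseteq(x,y^{n_i})$. Hence $c_i\ge2$.

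In all cases $c_i\ge\min(m_i-1,2)$. Outside $\cN^\circ$ we have $\sum_i(m_i-1)\ge2$, and the lemma follows.
\end{proof}

Write $p=(p',p'')\in(\C^2)^n\times(\C^2)^d$. For $f\in\cM_d$, $g\in\cM_n$ and $h\in\cM_m$, the form
\[
\theta_{f,g,h}=\frac{\Delta_g(p')\,\Delta_f(p'')}{\Delta_h(p)}\,\dd p
\]
is invariant under the product of the symmetric groups on $n$ and $d$ letters. It is therefore a rational top form on $\cN$, which is birational to $\Sym^n(\Af^2)\times\Sym^d(\Af^2)$. Let $\cN_h\subseteq\cN$ be the open set where $h$ is a basis of $R/I$. Every ideal of colength $k$ has a basis of standard monomials in $\cM_k$, so the sets $\cN_h$ cover $\cN$.

\begin{lemma}\label{LemCodimOne}
The variety $\cN^\circ$ is smooth, and $\theta_{f,g,h}$ is regular on $\cN^\circ\cap\cN_h$. It is nonzero at $(I,J)\in\cN^\circ\cap\cN_h$ if $g$ is a basis of $R/J$ and $f$ is a basis of $R/(I:J)$.
\end{lemma}

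\begin{proof}
If $R/I$ is reduced, the $p_i$ are local coordinates and there is nothing to prove. Otherwise exactly two points $p_a,p_b$, with $a<b$, collide. Let $\mathcal B$ be the blowup of $(\C^2)^m$ along $p_a=p_b$. Possibly after exchanging $x$ and $y$, local coordinates on $\mathcal B$ over our pair are
\[
s=x_b-x_a,\qquad (y_b-y_a)/s,\qquad p_i\quad(i\ne b).
\]
If $\beta$ is the corresponding volume form, then $\dd p=\pm s\beta$. The linear functionals $F\mapsto F(p_i)$ for $i\ne b$ and $F\mapsto(F(p_b)-F(p_a))/s$ are regular on $\mathcal B$, and they trivialize the bundle with fiber $R/I$. Hence $\Delta_h=s\bar\Delta_h$, where $\bar\Delta_h$ is regular and is nonzero exactly where $h$ is a basis.

Suppose $a\le n<b$. The scheme $\Hilb^{(2,1)}(\Af^2)$ is the blowup of the diagonal in $\Af^2\times\Af^2$, so $\mathcal B\to\cN$ is a local analytic isomorphism. The assertions follow from
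\[
\theta_{f,g,h}=\pm(\Delta_g\Delta_f/\bar\Delta_h)\,\beta .
\]
Suppose $a,b\le n$. Locally $\cN$ is the quotient of $\mathcal B$ by the involution exchanging $p_a$ and $p_b$, whose fixed locus is the divisor $s=0$. So $\cN$ is smooth, and a local generator of $\omega_\cN$ pulls back to a unit multiple of $s\beta$. As before $\Delta_g=s\bar\Delta_g$, and the assertions follow from
\[
\theta_{f,g,h}=\pm(\bar\Delta_g\Delta_f/\bar\Delta_h)\,s\beta .
\]
The case $a,b>n$ is the same, with $f$ in place of $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Criterion}]
By Corollary \ref{CorCM}, $\cN$ is normal and Cohen--Macaulay. Fix $h$. By Lemmas \ref{LemSmall} and \ref{LemCodimOne}, the forms $\theta_{f,g,h}$ are sections of $\omega_\cN$ on $\cN_h$. They satisfy the hypotheses of Lemma \ref{LemTest} for $X=\cN_h$: cover $\pi^{-1}(\cN_h)$ by the open sets where $g$ is a basis of $R/J$ and $f$ is a basis of $R/K$. Thus $\cN_h$ has rational singularities if and only if the measure $\sum_{f,g}|\theta_{f,g,h}|^2$ is locally finite on $\cN_h$.

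For $h'\in\cM_m$, the ratio $\Delta_{h'}/\Delta_h$ is the determinant of the matrix expressing $h'$ in the basis $h$, so it is regular on $\cN_h$. Hence $|\Delta_h|\le\Phi_m\le C|\Delta_h|$ on any compact subset of $\cN_h$. On such a subset, the measures $\sum_{f,g}|\theta_{f,g,h}|^2$ and $\Psi^2|\dd p|^2$ are bounded by constant multiples of each other. It follows that $\cN$ has rational singularities if and only if $\Psi^2|\dd p|^2$ is locally finite on $\cN$. Since $\cN\to\Sym^m(\Af^2)$ is proper, this means that $\Psi^2$ is integrable on bounded subsets of $(\C^2)^m$.

Finally, exchanging $n$ and $d$ only permutes the variables of $\Psi$.
\end{proof}

\section{Non-rational singularities}\label{SecNonRational}

We now test the criterion along the locus where all the points coincide.

\begin{thm}\label{ThmNonRational}
If $\delta(m)-\delta(n)-\delta(d)\ge2m-2$, then $\cN_{n,d}$ does not have rational singularities.
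\end{thm}

\begin{proof}
Write $p_i=q_i+c$, where $c\in\C^2$ and $q$ lies in the space $E=\{q:\sum_iq_i=0\}\cong\C^{2m-2}$. The span of the monomials of degree less than $m$ is stable under translations. Therefore
\[
\Phi_m(p)\le C\,\Phi_m(q)\le C|q|^{\delta(m)}\qquad\text{for }|c|\le1,\ |q|\le1.
\]
Choose $g\in\cM_n$ and $f\in\cM_d$ of total degrees $\delta(n)$ and $\delta(d)$. These sets of monomials are closed under taking divisors, so $\Delta_g$ and $\Delta_f$ are translation invariant. Thus $F(q)=\Delta_g(q')\Delta_f(q'')$ is a nonzero homogeneous polynomial on $E$ of degree $\delta(n)+\delta(d)$, and
\[
\Psi(p)\ge C^{-1}|F(q)|\,|q|^{-\delta(m)}.
\]
In polar coordinates on $E$, the integral of $\Psi^2$ over $|c|\le1$, $|q|\le1$ is at least a positive multiple of
\[
\int_0^1\rho^{\,2(\delta(n)+\delta(d)-\delta(m))}\,\rho^{\,4m-5}\,\dd\rho .
\]
By hypothesis the total exponent is at most $-1$. The integral diverges, and Theorem \ref{Criterion} applies.
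\end{proof}

\begin{cor}\label{CorExamples}
The variety $\cN_{n,d}$ does not have rational singularities if $(n,d)$ or $(d,n)$ is componentwise at least one of $(21,36)$, $(22,34)$, $(23,28)$.
\end{cor}

\begin{proof}
Formula \eqref{EqDelta} gives the following values.
\[
\begin{array}{c|c|c|c|c|c}
(n,d)&m&\delta(m)&\delta(n)&\delta(d)&2m-2\\ \hline
(21,36)&57&350&70&168&112\\
(22,34)&56&340&76&154&110\\
(23,28)&51&294&82&112&100
\end{array}
\]
In each row $\delta(m)-\delta(n)-\delta(d)=2m-2$. Now use Theorem \ref{ThmNonRational}, whose hypothesis is symmetric in $n$ and $d$, together with \eqref{EqMonotone}.
\end{proof}

\begin{remark}
These examples do not depend on \cite{SY}. If $\cN$ had rational singularities, it would be normal and Cohen--Macaulay, and nothing else from Section \ref{SecSmooth} is used in Section \ref{SecCriterion}.
\end{remark}

\section{Canonical forms on the commuting variety}\label{SecForms}

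In this section we reduce the rationality of $\cC_d$ to a bound on volumes of conjugacy classes. Let $G=\GL_d$. Let $T$ be its diagonal torus, and let $U$ and $U^-$ be the groups of upper and lower unitriangular matrices. Fix a $G$-invariant measure $\mu$ on $G/T$. Given $d$ distinct points $p_i=(x_i,y_i)\in\C^2$, put $\mathbf x=\operatorname{diag}(x_i)$, $\mathbf y=\operatorname{diag}(y_i)$, and
\[
\nu(p)=\mu\big\{gT:\ \|g\mathbf xg^{-1}\|^2+\|g\mathbf yg^{-1}\|^2\le\tfrac14\big\},
\]
where $\|\cdot\|$ is the Hilbert--Schmidt norm. The function $\nu$ is symmetric in $p_1,\dots,p_d$, because the Weyl group preserves $\mu$.

\begin{thm}\label{ThmForms}
If $\int|\Delta_f(p)|^2\,\nu(p)\,|\dd p|^2<\infty$ for all $f\in\cM_d$, then $\cC_d$ has rational singularities.
\end{thm}

We regard a point of $\cC_d$ as an $R$-module structure on $\C^d$. Let $\cC^\circ\subseteq\cC_d$ be the open set of cyclic modules, and let $\operatorname{ann}:\cC^\circ\to\Hilb^d$ be the morphism which sends a module to its annihilator.

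\begin{lemma}\label{LemEta}
The variety $\cC^\circ$ is smooth. For each $f\in\cM_d$ there is a regular top form $\eta_f$ on $\cC^\circ$ with the following properties.
\begin{enumerate}
\item It is nonzero at $(X,Y)$ if $f$ is a basis of $R/\operatorname{ann}(X,Y)$.
\item Its pullback under $(p,gT)\mapsto(g\mathbf xg^{-1},g\mathbf yg^{-1})$ is $\Delta_f(p)\,\dd p\wedge\gamma$, where $\gamma$ is a $G$-invariant volume form on $G/T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cP\subseteq\cC_d\times\C^d$ be the open subscheme of triples $(X,Y,v)$ such that $v$ is a cyclic vector. It is the frame bundle of the tautological bundle on $\Hilb^d$ \cite[Chapter 1]{Nak}. So $\cP$ is smooth, and so is its image $\cC^\circ$. The form $\dd p$ extends to a nowhere vanishing top form on $\Hilb^d$ \cite{Bea}. Its product with the Haar form $\dd g$ along the fibers is a nowhere vanishing top form $\Omega$ on $\cP$. Set
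\[
D_f=\det\big(f_1(X,Y)v,\dots,f_d(X,Y)v\big).
\]
This function is nonzero exactly where $f$ is a basis of $R/\operatorname{ann}(X,Y)$.

Parametrize a dense open subset of $\cP$ by $(p,g)\mapsto(g\mathbf xg^{-1},g\mathbf yg^{-1},g\mathbf 1)$, where $\mathbf 1=(1,\dots,1)^t$. Then $\Omega=\dd p\wedge\dd g$ and $D_f=\det(g)\Delta_f(p)$. On the big cell write $g=u^-ut$, with $u^-\in U^-$, $u\in U$ and $t=\operatorname{diag}(t_i)$. Up to a constant,
\[
\dd g=\gamma\wedge\bigwedge_i\frac{\dd t_i}{t_i},\qquad\text{where }\gamma=\dd u^-\wedge\dd u
\]
is an invariant volume form on $G/T$. The matrices $X,Y$ do not depend on $t$, whereas $v=u^-u\,(t_1,\dots,t_d)^t$ and $\det g=\prod_i t_i$. Hence
\[
D_f\,\Omega=\Delta_f(p)\,\dd p\wedge\gamma\wedge\dd v_1\wedge\dots\wedge\dd v_d .
\]
In other words, the section $D_f\Omega/(\dd v_1\wedge\dots\wedge\dd v_d)$ of the pullback of $\omega_{\cC^\circ}$ to $\cP$ is independent of $v$. It descends to the desired form $\eta_f$.
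\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmForms}]
Let $\Gamma'\subseteq\cC_d\times\Hilb^d$ be the closure of the graph of $\operatorname{ann}$. For $(X,Y,K)\in\Gamma'$, the zero-cycle of $K$ is the joint spectrum of $(X,Y)$. Thus $\Gamma'\to\cC_d$ is proper, and it is an isomorphism over $\cC^\circ$.

We claim that the part of $\Gamma'$ over $\cC_d\setminus\cC^\circ$ has codimension at least $2$. Choose $n\ge\binom d2$. By Theorem \ref{ThmSmooth}, the projection $\wtN\times_{\cC_d}\Gamma'\to\Gamma'$ is smooth and surjective. In particular the preimage of the graph of $\operatorname{ann}$ is dense in $\wtN\times_{\cC_d}\Gamma'$. This preimage is the graph of $(I,J)\mapsto I:J$ over a dense open subset of $\wtN$. Therefore $\wtN\times_{\cC_d}\Gamma'$ and $\wtN\times_\cN\Gamma$ are the same closed subset of $\wtN\times\Hilb^d$. As $J/I$ is cyclic on $\cN^\circ$, the claim follows from Lemma \ref{LemSmall}.

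The claim shows that each $\eta_f$ extends to a section of $\omega_{\cC_d}$. These sections satisfy the hypotheses of Lemma \ref{LemTest}, by Theorem \ref{Quoted} (2) and Lemma \ref{LemEta} (1). The map in Lemma \ref{LemEta} (2) is generically $d!$ to one. So the integral of $|\eta_f|^2$ over the ball $\|X\|^2+\|Y\|^2\le\frac14$ is a constant multiple of $\int|\Delta_f|^2\nu\,|\dd p|^2$, which is finite. Since $\eta_f$ is homogeneous under scaling, it is square integrable on every ball, and Lemma \ref{LemTest} concludes the proof.
\end{proof}

\section{A volume estimate}\label{SecVolume}

We now verify the hypothesis of Theorem \ref{ThmForms} for $d=10$.

\begin{thm}\label{ThmTen}
The variety $\cC_{10}$ has rational singularities.
\end{thm}

We bound $\Delta_f$ and $\nu$ separately, in terms of distances and angles. For distinct points of $\C^2$, with its Hermitian norm, let
\[
p_{ij}=p_j-p_i,\qquad e_{ij}=p_{ij}/|p_{ij}|,\qquad s_{ijk}=|\det(e_{ij},e_{jk})|.
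\]
We ignore the set of measure zero on which some $s_{ijk}$ vanishes.

\begin{lemma}\label{LemDet}
Let $2\le k\le10$ and $\alpha_k=\delta(k)/\binom k2$. For every $k$-tuple $f$ of distinct monomials there is a constant $C$ such that
\[
|\Delta_f(p)|\le C\prod_{i<j}|p_{ij}|^{\alpha_k}
\]
whenever all $|p_i|\le1$ and all $|p_{ij}|\le1$.
\end{lemma}

\begin{proof}
The sequence $\alpha_2,\dots,\alpha_{10}$ is
$1,\frac23,\frac46,\frac6{10},\frac8{15},\frac{11}{21},\frac{14}{28},\frac{17}{36},\frac{20}{45}$,
which is non-increasing. We use induction on $k$, noting that determinants of size $1$ are bounded. Let $\rho=\max|p_{ij}|$ and $q_i=(p_i-p_1)/\rho$. Expanding the monomials around $p_1$ expresses $\Delta_f(p)$ as a combination, with bounded coefficients, of finitely many determinants $\Delta_{f'}(\rho q)$. Each of them satisfies
\[
|\Delta_{f'}(\rho q)|\le\rho^{\delta(k)}|\Delta_{f'}(q)|.
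\]
Because $\rho^{\delta(k)}\prod|q_{ij}|^{\alpha_k}=\prod|p_{ij}|^{\alpha_k}$, it remains to prove the inequality for $q$, which has diameter $1$.

The graph joining the points at distance less than $1/k$ is disconnected. So we can divide the $q_i$ into two nonempty groups at mutual distance at least $1/k$. Take the Laplace expansion of $\Delta_{f'}(q)$ along these groups, and apply the induction hypothesis to both factors of each term. Since $|q_{ij}|\le1$, the resulting exponents may be lowered to $\alpha_k$. The distances between the two groups are bounded below, so they may be inserted in the product.
\end{proof}

\begin{lemma}\label{LemSublevel}
Let $0<\tau<1$. There is a constant $C$ such that, for all $\varepsilon>0$ and all $a,b,c,e\in\C$ with $c\ne0$, the set
\[
\{(z,w)\in\C^2:\ |z|\le1,\ |w|\le1,\ |czw+az+bw+e|\le\varepsilon\}
\]
has volume at most $C(\varepsilon/|c|)^{2\tau}$.
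\end{lemma}

\begin{proof}
For fixed $z$, the possible values of $w$ form a set of area at most
\[
\pi\min\Big(1,\frac{\varepsilon}{|cz+b|}\Big)^2\le\pi\Big(\frac{\varepsilon}{|c|}\Big)^{2\tau}\,|z+b/c|^{-2\tau}.
\]
The integral of the last factor over the unit disc is bounded independently of $b/c$.
\end{proof}

The first product in the next bound is the Jacobian that one sees with a single matrix. The second one is the gain coming from the equation $XY=YX$.

\begin{prop}\label{PropVolume}
Let $d\ge3$ and $0<\tau<1$. Then $\nu(p)=0$ unless all $|p_i|\le\frac12$, and
\[
\nu(p)\le C\prod_{i<j}|p_{ij}|^{-2}\ \prod_{j=3}^d\left(\frac{|p_{1j}|}{s_{1,j-1,j}}\right)^{2\tau}.
\]
\end{prop}

\begin{proof}
In the Iwasawa decomposition $G=KUT$, where $K$ is the unitary group, the measure $\mu$ is the image of the product of Haar measures on $K$ and $U$. The norm is $K$-invariant. So, up to a constant, $\nu(p)$ is the volume of the set of $u\in U$ such that the upper triangular matrices $X=u\mathbf xu^{-1}$ and $Y=u\mathbf yu^{-1}$ satisfy $\|X\|^2+\|Y\|^2\le\frac14$. Put $A_{ij}=(X_{ij},Y_{ij})\in\C^2$ for $i\le j$. Then $A_{ii}=p_i$, and $|A_{ij}|\le\frac12$ on this set. This proves the first assertion.

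Fix $p$. The equations $Xu=u\mathbf x$ and $Yu=u\mathbf y$ give
\begin{equation}\label{EqRecursion}
A_{ij}=u_{ij}\,p_{ij}-\sum_{i<l<j}u_{lj}\,A_{il}\qquad(i<j).
\end{equation}
Let $z_{ij}=\langle A_{ij},e_{ij}\rangle$, the Hermitian product being linear in the first argument. By \eqref{EqRecursion}, $z_{ij}$ is $|p_{ij}|u_{ij}$ plus a polynomial in the $u_{ab}$ with $b-a<j-i$. Thus $u\mapsto z$ is a polynomial change of coordinates with real Jacobian $\prod_{i<j}|p_{ij}|^2$, and it sends our set into the unit polydisc.

Call $z_{i_0i_1}z_{i_1i_2}\cdots z_{i_{r-1}i_r}$ a {\bf path} from $i_0$ to $i_r$, where $i_0<\dots<i_r$. By \eqref{EqRecursion} and induction on $j-i$, the function $u_{ij}$ and both entries of $A_{ij}$ are linear combinations of paths from $i$ to $j$. Moreover, the linear part of $A_{ij}$ is $z_{ij}e_{ij}$.

For $j\ge3$, the $(1,j)$ entry of $XY-YX=0$ reads
\[
P_j:=\sum_{1<l<j}\det(A_{1l},A_{lj})=-\det(A_{1j},p_{1j}).
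\]
Hence $|P_j|\le|p_{1j}|$ on our set. The polynomial $P_j$ is a combination of paths from $1$ to $j$ with at least two steps. This has two consequences.
\begin{enumerate}
\item[(i)] $P_j$ has degree at most $1$ in each of $z_{1,j-1}$ and $z_{j-1,j}$. The coefficient of their product is the constant $\det(e_{1,j-1},e_{j-1,j})$, of absolute value $s_{1,j-1,j}$.
\item[(ii)] The polynomials $P_3,\dots,P_{j-1}$ involve neither $z_{1,j-1}$ nor $z_{j-1,j}$.
\end{enumerate}
We bound the volume of the subset of the unit polydisc defined by $|P_j|\le|p_{1j}|$ for $3\le j\le d$. Integrate first over $(z_{1,d-1},z_{d-1,d})$, with all other variables fixed. By (ii), only the condition on $P_d$ involves these two variables. By (i) and Lemma \ref{LemSublevel}, the result is at most $C(|p_{1d}|/s_{1,d-1,d})^{2\tau}$, independently of the other variables. Repeat this for $j=d-1,\dots,3$, and then integrate the remaining variables over the unit disc. Dividing by the Jacobian gives the stated bound.
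\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmTen}]
Let $d=10$ and $\tau=\frac{15}{16}$. We may restrict to the region where all $|p_i|\le\frac12$. Let $G_1$ be the geometric mean of the $45$ distances $|p_{ij}|$. Let $G_2$ be the geometric mean of the $s_{ijk}$ over all ordered triples of distinct indices. Since $\nu$ is symmetric, Proposition \ref{PropVolume} holds for each ordering of the points. The geometric mean of these $10!$ inequalities is
\[
\nu\le C\,G_1^{-90+16\tau}\,G_2^{-16\tau}=C\,G_1^{-75}\,G_2^{-15}.
\]
As $\delta(10)=20$, Lemma \ref{LemDet} gives $|\Delta_f|^2\le C\,G_1^{40}$. Therefore
\[
|\Delta_f|^2\,\nu\le C\,G_1^{-35}\,G_2^{-15}.
\]
Now $G_1^{-35}G_2^{-15}$ is the geometric mean, over all orderings of the points, of the function
\[
H(p)=\prod_{i=1}^{9}|p_{i,i+1}|^{-35/9}\ \prod_{i=1}^{8}s_{i,i+1,i+2}^{-15/8}.
\]
By the inequality of arithmetic and geometric means, it is enough to show that $H$ is integrable on our region.

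Use $p_1$ and the vectors $q_i=p_{i,i+1}$, which satisfy $|q_i|\le1$, as coordinates. For a unit vector $e\in\C^2$, the integral
\[
\int_{q\in\C^2,\ |q|\le1}|q|^{-35/9}\,\big|\det(e,q/|q|)\big|^{-15/8}\,|\dd q|^2
\]
does not depend on $e$, by unitary invariance. Its radial part converges because $35/9<4$, and its spherical part converges because $15/8<2$. Integrating successively over $q_9,q_8,\dots,q_1$ and $p_1$, we find that $H$ is integrable. Theorem \ref{ThmForms} now applies.
\end{proof}

\section{Proof of the main theorem}\label{SecProof}

\begin{proof}[Proof of Theorem \ref{Main}]
Irreducibility and the dimension are given by Theorem \ref{Quoted} (1) and the Lefschetz principle. For the other statements we may take $S=\Af^2_\C$, by Remark \ref{RemPlane}. The rest of (1) is then Corollary \ref{CorCM}.

By Theorem \ref{ThmTen} and Corollary \ref{CorCM}, $\cN_{n,10}$ has rational singularities for every $n$. By \eqref{EqMonotone}, so does $\cN_{n,d}$ for all $d\le10$. The symmetry in Theorem \ref{Criterion} gives the case $n\le10$, and (2) is proved.

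For (3), we may assume by symmetry that $21\le n\le d$ and $n+d\ge57$. If $n=21$ then $d\ge36$, if $n=22$ then $d\ge35$, and if $n\ge23$ then $d\ge29$. In each case Corollary \ref{CorExamples} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorIntro}]
For (1), apply Corollary \ref{CorCM} and Theorem \ref{Main} to $\cN_{n,d}$ with $n$ large.

For (2), the question is local, so we may assume that $\cE$ is the trivial bundle on $\Af^2$. The frame bundle of the universal quotient on $\Quot^d(\cE)$ is the open subscheme of $\cC_d\times(\C^d)^r$ where the $r$ vectors generate the module. Hence $\Quot^d(\cE)$ has rational singularities if and only if $\cC_d$ has rational singularities at all modules generated by $r$ elements. This settles the case $d\le10$.

If $d\ge36$, then $\cN_{21,d}$ has a non-rational point $(I,J)$ by Corollary \ref{CorExamples}. By Theorem \ref{ThmSmooth}, $J/I$ is a non-rational point of $\cC_d$. An ideal of finite colength and order $a$ in a regular local ring of dimension $2$ has colength at least $\binom{a+1}2$, and it is generated by $a+1$ elements, by Hilbert--Burch. So $J$ is locally generated by $7$ elements, and the finite length module $J/I$ is generated by $7$ elements. For $d\ge21$, the same argument with $\cN_{36,d}$ produces a non-rational point generated by $9$ elements.
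\end{proof}

We record one more byproduct, which concerns a fixed $n$ and all $m$ at once.

\begin{cor}\label{CorThreshold}
For $n\ge2$, the following are equivalent:
\begin{enumerate}
\item $\Hilb^{(m,n)}(\Af^2)$ has rational singularities for every $m>n$;
\item $\Hilb^{(m,n)}(\Af^2)$ has rational singularities for $m=\binom{n+1}2$;
\item $\cC_n$ has rational singularities.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem \ref{Criterion}, we may replace $\Hilb^{(m,n)}(\Af^2)$ by $\cN_{m-n,n}$. Since $\binom{n+1}2-n=\binom n2$, the result follows from Corollary \ref{CorCM}.
\end{proof}

\section{Conclusions and open problems}\label{SecConclusions}

\subsection{The exact threshold}
Let $n_0$ be the largest integer such that $\Hilb^{(m,n_0)}(S)$ has rational singularities for all $m$. By \eqref{EqMonotone} and Corollary \ref{CorThreshold}, the same then holds for every $n\le n_0$, and $n_0$ is also the largest $d$ for which $\cC_d$ has rational singularities. The result of \cite{RS} says that $n_0\ge2$. We have proved that
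\[
10\le n_0\le20,
\]
but we have not determined $n_0$. The argument of Section \ref{SecVolume} uses only the first row of the equation $XY=YX$. It requires $\binom d2-\delta(d)<3d-4$, which fails for $d=11$.

\begin{question}
Does $\cC_{20}$, or equivalently $\Hilb^{(210,20)}(\Af^2)$, have rational singularities?
\end{question}

A positive answer would give $n_0=20$. It would leave only finitely many pairs $(m,n)$ undecided by Theorem \ref{Main}.

\subsection{Positive characteristic}
Theorem \ref{ThmSmooth} and its proof are valid over any algebraically closed field, whereas Theorem \ref{Criterion} is analytic.

\begin{question}
In positive characteristic, is $\Hilb^{(m,n)}(\Af^2)$ $F$-rational if and only if $\Hilb^{(m,m-n)}(\Af^2)$ is?
\end{question}

For $n=2$, a positive answer would reduce the question on $F$-rationality in \cite[Section 9.1]{RS} to the determinantal variety $\cC_2$.

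\end{document}
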